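\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\begin{document}
\title{\Large \bf Uniqueness of solutions to the logarithmic Minkowski problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small
{\bf Abstract:} We study the logarithmic Minkowski problem in $\R^n$ for densities $1/\lambda<f<\lambda$, where $\lambda$ is arbitrary and $n$ is large depending on $\lambda$. No symmetry, regularity or closeness to a constant is assumed. We prove that uniqueness is decided by the length of one explicit vector $z_f$, with a sharp threshold at $\sqrt{2\log n/n}$. Below the threshold there is exactly one solution, and above it there are uncountably many. For positive solutions the threshold is $1$: below it there is exactly one, and above it there is none. The same statements hold for self-similar solutions of the anisotropic Gauss curvature flow.
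\end{minipage}
\end{center}

\vskip 20pt

\section{\bf Introduction}

We work in $\R^n$, with unit ball $B$, unit sphere $\Sn$ and uniform probability measure $\sigma$ on $\Sn$. Let $\mathcal{K}^n$ be the class of convex bodies that contain the origin, possibly as a boundary point. A body $K\in\mathcal{K}^n$ has a support function $h_K$ and a surface area measure $S_K$, and its cone-volume measure is $dV_K=\frac1n h_K\,dS_K$.

\medskip
\noindent{\bf Logarithmic Minkowski problem.} Given a finite Borel measure $\mu$ on $\Sn$, decide whether $\mu=V_K$ for some $K\in\mathcal{K}^n$, and whether $K$ is unique.
\medskip

For $n\mu=f\Hn$ the problem is the weak form $h_K\,dS_K=f\,d\Hn$ of the Monge-Amp\`ere equation
\begin{equation}\label{eq}
h_K\det(\nabla^2h_K+h_KI)=f .
\end{equation}
By a {\it solution} we mean a body $K\in\mathcal{K}^n$ satisfying the weak form. It is {\it positive} if $h_K>0$. When $f$ is smooth and positive, positive solutions are smooth and strictly convex by Caffarelli's theory \cite{Caf}. Solutions of \eqref{eq} are the bodies that shrink homothetically under the anisotropic Gauss curvature flow, whose speed is the Gauss curvature times the value of $f$ at the outer normal.

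Existence was settled for even measures by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13}. Chen, Li and Zhu \cite{CLZ} showed that the same condition is sufficient without symmetry. In particular, \eqref{eq} has a solution whenever $f$ lies between two positive constants.

Uniqueness can fail already in the plane \cite{Y}, and it has been proved mainly in two situations. In the first, the position of the bodies is prescribed. For origin-symmetric bodies the question is tied to the logarithmic Brunn-Minkowski conjecture \cite{BLYZ12,KM,CHLL}, a proof of which was recently given in \cite{OAI}. Liu, Sun and Xiong \cite{LSX} extended it to bodies with centroid at the origin. For a general $f$, however, the centroid of a solution is one of the unknowns. In the second situation $f$ is nearly constant. Constant $f$ was treated by Firey \cite{Fi}, Andrews \cite{A99}, and Brendle, Choi and Daskalopoulos \cite{BCD}. Chen, Feng and Liu \cite{CFL} proved uniqueness in $\R^3$ when $\|f-1\|_{C^\alpha}$ is small. B\"or\"oczky and Saroglou \cite{BS} did so in every dimension, with a smallness constant that depends on $n$ and comes from compactness; see also \cite{HI,BCLS}. In \cite{CFL}, uniqueness for general positive $f$ in higher dimensions is singled out as a challenging problem.

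In this paper, we solve this problem asymptotically, as $n\to\infty$, for all densities between two fixed positive constants. Set
\begin{equation*}
z_f=\Big(\int_{\Sn}u\otimes u\,f\,d\sigma\Big)^{-1}\int_{\Sn}u\,f\,d\sigma,\qquad d_n=\sqrt{\frac{2\log n}{n}} .
\end{equation*}
For example, the translated ball $B+z$ has $f=1+z\cdot u$ and $z_f=z$.

\begin{stmt}{Theorem 1.1}
For every $\lambda>1$ and $\delta\in(0,1)$ there is $n_0=n_0(\lambda,\delta)$ with the following property. Let $n\ge n_0$, and let $f$ be measurable on $\Sn$ with $1/\lambda<f<\lambda$.

{\rm (i)} If $|z_f|\le(1-\delta)d_n$, then \eqref{eq} has exactly one solution, and it is positive.

{\rm (ii)} If $|z_f|\ge(1+\delta)d_n$, then \eqref{eq} has uncountably many solutions. More precisely, for each $e$ in a nonempty open subset of $\Sn$ there is a solution whose only facet passes through the origin and has outer normal $-e$.
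\end{stmt}

\begin{stmt}{Theorem 1.2}
Under the same assumptions, \eqref{eq} has exactly one positive solution if $|z_f|\le1-\delta$, and no positive solution if $|z_f|\ge1+\delta$.
\end{stmt}

\begin{stmt}{Corollary 1.3}
Let $\epsilon_n$ be the supremum of all $\epsilon$ such that \eqref{eq} has a unique solution whenever $\|f-1\|_{L^\infty}\le\epsilon$. Then $\epsilon_n=(1+o(1))\sqrt{\pi\log n}\,/\,n$.
\end{stmt}

\begin{stmt}{Remark 1}
Even densities have $z_f=0$. So in high dimensions the Gauss curvature flow with an even anisotropy $1/\lambda<f<\lambda$ has only one self-similar solution among all convex bodies, and it is origin-symmetric. On the other hand, a unit ball whose centre is moved by only $2d_n$ is no longer determined by its cone-volume measure.
\end{stmt}

The uniqueness statements rest on the following estimate.

\begin{stmt}{Lemma 1}
Under the assumptions of Theorem 1.1, let $\int f\,d\sigma=1$ and let $K$ solve \eqref{eq}. If $|z_f|\le(1-\delta)d_n$, then $K$ is positive. If $K$ is positive, then
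\begin{equation}\label{main}
(1-Cn^{-1/6})B\subset K-z_f\subset(1+Cd_n)B,\qquad \int_{\Sn}h_K\,d\sigma\le1+\frac Cn,
\end{equation}
where $C$ depends only on $\lambda$.
\end{stmt}

An upper bound for $h_K$ in terms of $\lambda$ was proved for $n=3$ in \cite{CFL} and for $n=4$ in \cite{BS}, by compactness arguments. Solutions with the origin on the boundary are known for particular densities; see \cite{A00,CW,BBC,CKL}. Theorem 1.1 describes when they occur in high dimensions.

The threshold has a simple explanation. Let $b$ be the centroid of a solution. In most directions $h_K$ is very close to $1+b\cdot u$, so $n\int ufh_K^{-1}d\sigma$ is approximately a positive definite matrix applied to $z_f-b$. Since $\int u\,dS_K=0$, either $b$ is close to $z_f$, or the difference is balanced by a part of $\partial K$ where $h_K=0$, which the equation does not see. Such a part must have roughly the area of a section of $B$ at distance $d_n$ from the centre. It can therefore pass through the origin only if $|z_f|$ is at least about $d_n$.

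The main difficulty is that a solution might a priori be arbitrarily long and arbitrarily thin. We exclude this by applying the inequality of \cite{LSX} to the recentred body, and comparing the result with the Blaschke-Santal\'o inequality. Uniqueness then follows from a second variation estimate, obtained by the Reilly formula method of Kolesnikov and Milman \cite{KM}. The solutions themselves are constructed by a fixed point argument.

\begin{stmt}{Remark 2}
The results are asymptotic. They do not decide uniqueness in a fixed dimension when $\lambda$ is very large, even for even $f$, and they say nothing inside the two windows $|z_f|=(1+o(1))d_n$ and $|z_f|=1+o(1)$.
\end{stmt}

Section 2 fixes the notation and states the results that we use. Lemma 1 is proved in Section 3, Theorem 1.2 in Section 4, and Theorem 1.1 and its corollary in Section 5.

\section{\bf Preliminaries}

The constants $C,c>0$, and those in $O(\cdot)$ and $o(\cdot)$, depend only on $\lambda$ and $\delta$. The dimension $n$ is always large in terms of $\lambda$ and $\delta$. We write $\E g=\int g\,d\sigma$, $\E[g;G]=\int_Gg\,d\sigma$, and $\|g\|_q$ for the norm in $L^q(\sigma)$. General references are \cite{Sch} and \cite{BGVV}.

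For a convex body $K$ of volume $V(K)$ put
\begin{equation*}
\Vb(K)=\frac{V(K)}{V(B)},\qquad N_K=\frac{S_K}{nV(K)} .
\end{equation*}
Then $\int u\,dN_K=0$ and $\int h_K\,dN_K=1$. Multiplying $f$ by a constant dilates the solutions and does not change $z_f$. So, after enlarging $\lambda$, we assume $\E f=1$. The solutions of \eqref{eq} are then the bodies in $\mathcal{K}^n$ with $\Vb(K)=1$ that satisfy the dilation invariant equation
\begin{equation}\label{neq}
h_K\,dN_K=f\,d\sigma .
\end{equation}
We write $z=z_f$ and $T=n\E[f\,u\otimes u]$. Thus $\lambda^{-1}I\le T\le\lambda I$, $Tz=n\E[fu]$ and $|z|\le C\sqrt n$.

By Minkowski's theorem, a finite measure with barycentre $0$ that is not carried by a great subsphere equals $N_P$ for exactly one {\it centred} body $P$, that is, one with centroid $0$. This body depends continuously on the measure. The inequalities of Minkowski and Urysohn read
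\begin{equation}\label{mink}
\int h_L\,dN_K\ge\Big(\frac{V(L)}{V(K)}\Big)^{1/n},\qquad \E h_K\ge\Vb(K)^{1/n}.
\end{equation}
Let $P$ be centred and $p=h_P$. The Blaschke-Santal\'o inequality and the bound $p^{-n}\ge e^{n(1-p)}$ give
\begin{equation}\label{BS}
\E p^{-n}\le\frac1{\Vb(P)},\qquad \|(1-p)_+\|_2^2\le\frac{2}{n^2\Vb(P)} .
\end{equation}
Each half-space through $0$ contains at least the fraction $e^{-1}$ of $V(P)$ (Gr\"unbaum). There is an origin-symmetric ellipsoid $\mathcal{E}$ with $\mathcal{E}\subset P\subset n\mathcal{E}$ \cite{KLS}.

For any convex body, $W=\nabla^2h_K+h_KI$ exists almost everywhere. The absolutely continuous part of $S_K$ has density $\det W$. The distribution $\Delta h_K+(n-1)h_K$ is a nonnegative measure whose absolutely continuous part has density $\tr W$.

On the sphere we use the logarithmic Sobolev inequality and its consequence \cite{BGL,AS}
\begin{equation}\label{lsi}
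\operatorname{Ent}_\sigma(g^2)\le\frac2{n-1}\E|\nabla g|^2,\qquad \|g-\E g\|_q\le C\sqrt{q/n}\,\|\nabla g\|_q\quad(q\ge2).
\end{equation}
An $R$-Lipschitz function satisfies $\sigma(|g-\E g|>s)\le2e^{-cns^2/R^2}$. For a unit vector $v$,
\begin{equation}\label{cap}
\E e^{s\,u\cdot v}\le e^{s^2/(2n)}\quad(s\in\R),\qquad \sigma(u\cdot v>s)\le(1-s^2)^{(n-1)/2}\quad(0\le s\le1).
\end{equation}

Two deeper results are needed. The first is the limit $p\to0$ of \cite[Theorem 1.5]{LSX}. It is used only in Steps 1 and 2 of the proof of Lemma 1.

\begin{stmt}{Theorem A (Liu, Sun and Xiong)}
Let $P$ be centred, let $L$ be a convex body with $0$ in its interior, and put $\Psi(L)=\min_{\xi\in\R^n}\int_Le^{-\xi\cdot x}dx$. Then
\begin{equation*}
n\int h_P\log\frac{h_L}{h_P}\,dN_P\ge\log\frac{\Psi(L)}{V(P)} .
\end{equation*}
If $L$ is centred, then $\Psi(L)=V(L)$.
\end{stmt}

\begin{stmt}{Theorem B (Klartag \cite{Kl})}
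Let $\rho$ be a log-concave probability density on $\R^k$, $k\le n$, with covariance matrix $\Sigma$. Then $\|\rho\|_\infty^{1/k}(\det\Sigma)^{1/(2k)}\le C\sqrt{\log n}$, and $\operatorname{Var}_\rho(g)\le C\log n\,\|\Sigma\|_{\rm op}\int|\nabla g|^2\rho$ for smooth $g$. Here $C$ is absolute.
\end{stmt}

We denote by $\Cov(K)$ the covariance matrix of the uniform distribution on $K$.

\section{\bf A priori estimate}

We prove four auxiliary lemmas and then Lemma 1. The first turns an $L^1$ bound into an outer bound.

\begin{stmt}{Lemma 3.1}
Let $P$ be a convex body, $p=h_P$ and $\Lambda\ge1$. If $\|p-1\|_1\le\Lambda/n$ and $S_P\ge e^{-\Lambda}\Hn$, then
\begin{equation*}
\|(p-1)_+\|_q\le\frac{9\Lambda\sqrt q}{n}\quad(q\ge2),\qquad \max p\le1+C\Lambda d_n .
\end{equation*}
\end{stmt}

{\bf Proof.} We have $\tr W\ge(n-1)(\det W)^{1/(n-1)}\ge n-1-\Lambda$ almost everywhere. So $g_0=p-1+\Lambda/(n-1)$ satisfies $\Delta g_0+(n-1)g_0\ge0$ as a distribution. Let $g=(g_0)_+$. Testing with $g^{q-1}$ gives $(q-1)\E[g^{q-2}|\nabla g|^2]\le(n-1)\E g^q$. By \eqref{lsi},
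\begin{equation*}
\frac{d}{dq}\log\|g\|_q=\frac{\operatorname{Ent}_\sigma(g^q)}{q^2\,\E g^q}\le\frac1{2(q-1)} .
\end{equation*}
Hence $\|g\|_q\le\sqrt{q-1}\,\|g\|_2$. Together with $\|g\|_2^3\le\|g\|_1\|g\|_4^2$, this gives $\|g\|_2\le3\|g\|_1\le9\Lambda/n$, and the first claim follows.

If $R=\max p=p(v)$, then $p(u)\ge R\,u\cdot v$. The cap $\{u\cdot v\ge1-1/n\}$ has measure at least $n^{-n}$. Taking $q=n\log n$, we get $R(1-1/n)-1\le e\|(p-1)_+\|_q\le C\Lambda d_n$. \eop

\begin{stmt}{Lemma 3.2}
Let $p\in C(\Sn)$, $|b|\le\sqrt n$ and
\begin{equation}\label{G}
G=\{u\in\Sn:\ |p(u)-1|\le1/4,\ |b\cdot u|\le1/4\}.
\end{equation}
If $\sigma(G^c)\le n^{-10}$, then
\begin{equation*}
\Big|n\E\Big[\frac{fu}{p+b\cdot u};G\Big]-T(z-b)\Big|\le C\Big(\frac1n+\frac{|b|^2}{\sqrt n}+\min\big\{nd_n\|p-1\|_1,\ \sqrt n\,\|p-1\|_2\big\}\Big).
\end{equation*}
\end{stmt}

{\bf Proof.} We have $T(z-b)=n\E[fu(1-b\cdot u)]$, and $G^c$ contributes $O(1/n)$ to this integral. On $G$,
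\begin{equation*}
\big|(p+b\cdot u)^{-1}-(1-b\cdot u)\big|\le2|p-1|+4(b\cdot u)^2 .
\end{equation*}
Fix a unit vector $v$. Then $n\E[|u\cdot v|(b\cdot u)^2]\le C|b|^2/\sqrt n$. It remains to bound $n\E[|u\cdot v||p-1|;G]$. We either use the Cauchy-Schwarz inequality, or discard the set $\{|u\cdot v|>3d_n\}$, which has measure at most $2n^{-9}$. \eop

Inner bounds will come from slicing. Let $P$ be centred, $p=h_P$, and let $v$ be a unit vector. Let $Q$ be either $P$ or $P\cap\{y\cdot e\le\eta\}$, where $e\perp v$ and $\eta>0$. For $0\le x<h_Q(v)$ put
\begin{equation*}
Q_x=Q\cap\{y\cdot v>x\},\qquad \theta(x)=\frac{V(Q_x)}{V(P)},\qquad \rho=-\theta' .
\end{equation*}
Let $N^x\le N_P$ be the part of $N_P$ that comes from $\partial P\cap Q_x$. The divergence theorem on $Q_x$, for the fields $v$ and $y$, gives
\begin{equation}\label{slice}
\frac{\rho}{n}=\int u\cdot v\,dN^x,\qquad \int p\,dN^x\le\theta+\frac{x\rho}{n},
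\end{equation}
with equality in the second relation when $Q=P$.

\begin{stmt}{Lemma 3.3}
Let $P$ be centred with $\Vb(P)\ge c$. Suppose $N_P=N_0+N_1+a\delta_{-e}$ is a sum of nonnegative measures, where $e\in\Sn$, $N_0\le n^3\sigma$ and $N_1(\Sn)\le n^{-n/3}$.

{\rm (a)} If $a=0$, then $p\ge1-Cn^{-1/6}$.

{\rm (b)} If $p\le1+Cd_n$, then for each unit vector $v\perp e$ there is $y\in P$ with $y\cdot v\ge0.65$ and $y\cdot e\le n^{-1/5}$.
\end{stmt}

{\bf Proof.} In (a) let $Q=P$ and $H=\min p=p(v)$; we may assume $H<1$. In (b) let $Q=P\cap\{y\cdot e\le n^{-1/5}\}$ and $H=0$. In this case $P\setminus Q$ lies in a ball of radius $1-n^{-2/5}/4$, so its volume is $o(V(P))$. In both cases $\theta(0)\ge1/3$ by Gr\"unbaum's inequality.

The function $w=(n^7/\theta)^{1/n}$ increases from $w(0)\le1+Cd_n^2$ to $\infty$. Consider $x$ with $w\le n^{1/4}$, and put
\begin{equation*}
Y=\frac{\sqrt{w^2-1}}{\max\{1,Hw\}}\ge\sqrt{1-w^{-2}}\ge n^{-1/2}.
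\end{equation*}
By \eqref{cap} and \eqref{BS}, the set $\{u\cdot v>\sqrt{1-w^{-2}}\}\cup\{p<1/w\}$ has $\sigma$-measure at most $nw^{-n}=n^{-6}\theta$. Its $(N_0+N_1)$-measure is therefore at most $2n^{-3}\theta\le Y\theta/n$. Outside this set we have $u\cdot v\le Yp$, and the atom contributes nothing to $\int u\cdot v\,dN^x$. So \eqref{slice} gives
\begin{equation*}
\frac\rho n\le Y\Big(\Big(1+\frac1n\Big)\theta+\frac{x\rho}n\Big).
\end{equation*}
Since $w'/w=\rho/(n\theta)$, this implies $w'/Y\le(1+1/n)(xw)'$. Integrating up to the point where $w=M$, with $2\le M\le n^{1/4}$, we obtain
\begin{equation*}
\Big(1+\frac1n\Big)Mh_Q(v)\ge H\sqrt{M^2-1}+\int_1^M\frac{(1-Hw)_+}{\sqrt{w^2-1}}\,dw-Cd_n .
\end{equation*}
For (b) take $M=2$ and note that $\frac12\operatorname{arccosh}2>0.658$. For (a) take $M=n^{1/4}$ and write $H=1-\epsilon$. The interval $[1,1+\epsilon/2]$ contributes at least $\epsilon^{3/2}/6$ to the integral. As $h_Q(v)=H$, we get $\epsilon^{3/2}\le Cn^{-1/4}$. \eop

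The next lemma is a form of Aleksandrov's estimate for sections.

\begin{stmt}{Lemma 3.4}
If $K\in\mathcal{K}^n$ satisfies \eqref{neq} and $\varrho=\Vb(K)^{1/n}$, then $\sigma(h_K\le\epsilon)\le\sqrt\lambda\,(4\epsilon/\varrho)^{n/2}$ for all $\epsilon>0$. In particular $\|1/h_K\|_2\le C/\varrho$.
\end{stmt}

{\bf Proof.} The convex body $Q=\{\xi\in B:h_K(\xi)\le\epsilon\}$ has $\Vb(Q)\ge\sigma(h_K\le\epsilon)$. Let $\xi_0$ be its centroid and let $\omega\subset\Sn$ be the radial projection of $(Q+\xi_0)/2$. Then $\sigma(\omega)\ge2^{-n}\Vb(Q)$. Suppose $x\in\partial K$ has an outer normal $\xi\in(Q+\xi_0)/2$. For $\eta\in(Q-\xi_0)/2$ we have $\xi+\eta\in Q$, and so $x\cdot\eta\le h_K(\xi+\eta)-h_K(\xi)\le\epsilon$. Thus the segment $[0,x]$ lies in $2\epsilon(Q-\xi_0)^\circ$. By the Blaschke-Santal\'o inequality,
\begin{equation*}
\lambda^{-1}2^{-n}\Vb(Q)\,\varrho^n\le\frac{V_K(\omega)}{V(B)}\le\frac{(2\epsilon)^n}{\Vb(Q)} .
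\end{equation*}
This proves the lemma. \eop

{\bf Proof of Lemma 1.} We dilate $K$ so that $h=h_K$ has $\E h=1$. Let $b$ be the centroid of $K$, and put
\begin{equation*}
P=K-b,\qquad p=h_P=h-b\cdot u,\qquad N=N_K=N_P,\qquad R=\max p .
\end{equation*}
Then $\E p=1$, which gives $|b|\le R\le C\sqrt n$. By \eqref{neq}, $h>0$ almost everywhere, and $dN=fh^{-1}d\sigma$ on $\{h>0\}$. Steps 1 and 2 apply to every solution.

{\bf Step 1.} We show that $R\le Cn^{9/20}$. Apply Theorem A with $L=P+ty$ and small $t$. Since $\log(\Psi(L)/V(P))=-\frac{t^2}2\,y\cdot\Cov(P)^{-1}y+o(t^2)$ as $t\to0$, the terms of order $t^2$ give
\begin{equation*}
y\cdot\Cov(P)^{-1}y\ge n\int\frac{(y\cdot u)^2}{p}\,dN\ge\frac{n}{16\lambda}\E\big[(y\cdot u)^2;\ h\le4,\ p\le4\big]\ge c|y|^2 .
\end{equation*}
The last step holds because the set in question has measure at least $1/2$. So the eigenvalues $s_1^2\ge\dots\ge s_n^2$ of $\Cov(P)$ are at most $C$.

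Let $P_k$ be the projection of $P$ on the span of the first $k$ eigenvectors. Theorem B, applied to the corresponding marginal, shows that $P_k$ has volume radius at least $c\sqrt k\,s_k/\sqrt{\log n}$. Projection does not increase the mean width. Hence Urysohn's inequality in dimension $k$ gives $1=\E p\ge c\,ks_k/\sqrt{n\log n}$, and
\begin{equation*}
\tr\Cov(P)\le C\sum_{k}\min\{1,\ k^{-2}n\log n\}\le C\sqrt{n\log n}.
\end{equation*}

Let $u$ have law $f\sigma$, and let $X\in\partial K$ be the almost surely unique point with outer normal $u$. By \eqref{neq}, $X$ has the cone measure of $K$ as its law. So $Z=tX$ is uniform on $K$ if $t$ is independent of $X$ with density $nt^{n-1}$ on $[0,1]$. The conditional mean of $Z-b$ given $X$ is $\frac{n}{n+1}(X-b-b/n)$. By Jensen's inequality and Borell's lemma, the $q$-th moment norm of $|X-b|$ is at most $Cq(n\log n)^{1/4}$. Since $|\nabla p|\le|X-b|$ and $f>1/\lambda$, \eqref{lsi} gives
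\begin{equation*}
\|p-1\|_q\le Cq^{3/2}n^{-1/4}(\log n)^{1/4}\le1\qquad\text{for }q=n^{1/10}.
\end{equation*}
As $\|p\|_q\ge R\|(u_1)_+\|_q\ge cR\sqrt{q/n}$, the claim follows.

Define $G$ by \eqref{G}, and put
\begin{equation*}
D=n\|p-1\|_1,\qquad m=n\int_{G^c}p\,dN,\qquad \Phi=n\int_Gu\,dN=-n\int_{G^c}u\,dN .
\end{equation*}
Both $p$ and $b\cdot u$ are $R$-Lipschitz, so
\begin{equation}\label{rough}
\sigma(G^c)\le4e^{-cn^{1/10}},\qquad D\le Cn^{19/20}.
\end{equation}
In particular $n\int_{G^c}h\,dN\le n^{-5}$, and therefore
\begin{equation}\label{force}
0\le m\le\Phi\cdot b+n^{-5},\qquad \Phi\cdot y\ge-n^{-5}\quad\text{for all }y\in K .
\end{equation}

{\bf Step 2.} We show that
\begin{equation}\label{key}
D\le C(1+m\log n),\qquad\text{and}\qquad \log\Vb(P)\ge-C(1+m\log n)\ \text{ if }m\le1/2 .
\end{equation}
Let $\mathcal{E}\subset P\subset n\mathcal{E}$ have semi-axes $a_1\le\dots\le a_n$. For $0<t\le n^{-2}$ let $A_t$ be the linear map that stretches the $i$-th axis by $\max\{1,t/a_i\}$. Then $(A_t-I)P\subset ntB$, so $h_{A_tP}\le p+1/n$. The ellipsoid $L=A_t^{-1}B$ satisfies $h_L\le1$ and $h_L\le p/t$. We insert the first bound on $G$ and the second on $G^c$ into Theorem A. This gives
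\begin{equation}\label{At}
\log\Vb(A_tP)\ge J-m\log\frac1t,\qquad\text{where }J=n\E[\omega\log p],\quad \omega=\frac{fp}{h}\mathbf 1_G .
\end{equation}
Note that $\E\omega=1-m/n$, and that $1/(2\lambda)\le\omega\le3\lambda$ on $G$.

Put $\phi=n\log(p+1/n)$ and $\kappa=-\log\E e^{-\phi}$. By Jensen's inequality $\kappa\le1$. By \eqref{BS} for $A_tP$ and \eqref{At}, with $t=n^{-2}$,
\begin{equation*}
\kappa\ge J-2m\log n\ge\E[\omega\phi]-2-2m\log n .
\end{equation*}
Hence $\E[\omega(\phi-\kappa)]\le3+2m\log n$. Also $\E(\kappa-\phi)_+\le\E e^{\kappa-\phi}=1$. It follows that $\E[|\phi-\kappa|;G]\le C(1+m\log n)$. On $G$ we have $|p+1/n-e^{\kappa/n}|\le2|\phi-\kappa|/n$, and $G^c$ is negligible by \eqref{rough}. So $p$ is within $C(1+m\log n)/n$ of a constant in $L^1$. Since $\E p=1$, this is the first claim.

We have $J\ge-CD$. If $a_1\ge n^{-2}$, the second claim is \eqref{At} with $t=n^{-2}$. Otherwise, \eqref{At} with $t=a_1$ gives $\log\Vb(P)\ge-CD-m\log(1/a_1)$. Urysohn's inequality for $A_{n^{-2}}P$ gives $\Vb(P)/(n^2a_1)\le e$. Eliminating $a_1$, we get $(1-m)\log\Vb(P)\ge-CD-m(1+2\log n)$, as required.

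{\bf Step 3.} We show that $m\le Cd_n^2$ under either hypothesis of the lemma.

\noindent{\bf CASE I.} Suppose $K$ is positive, and let $\varrho=\Vb(K)^{1/n}$. By Lemma 3.4 and \eqref{rough}, $N(G^c)=\E[f/h;G^c]\le n^{-5}/\varrho$. By \eqref{mink} with $L=B$, we have $1/\varrho\le N(\Sn)\le2+n^{-5}/\varrho$. So $\varrho\ge1/3$, and
\begin{equation}\label{caseI}
m\le n^{-3},\qquad|\Phi|\le n^{-3}.
\end{equation}

\noindent{\bf CASE II.} Suppose $|z|\le(1-\delta)d_n$. By \eqref{force}, Lemma 3.2 and $|b|=o(\sqrt n)$,
\begin{equation*}
m\le-\frac{|b|^2}{2\lambda}+Cd_n(1+D)|b|+n^{-5}\le Cd_n^2(1+D)^2 .
\end{equation*}
Then \eqref{key} gives $D\le C+Cn^{-1}(\log n)^2(1+D)^2$. By \eqref{rough} the last term is $o(1+D)$. Hence $D\le C$ and $m\le Cd_n^2$.

In both cases \eqref{key} now gives $D\le C$ and $c\le\Vb(P)\le1$. Moreover $S_P\ge\Vb(P)fh^{-1}\Hn$ and $h\le2R$. Lemma 3.1 with $\Lambda=C\log n$ shows that $R\le2$. We may then apply it again with $\Lambda=C$. Using also \eqref{BS} and Lemma 3.2, we obtain
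\begin{equation}\label{fine}
R\le1+Cd_n,\qquad\|p-1\|_2\le\frac Cn,\qquad|\Phi-T(z-b)|\le\frac C{\sqrt n} .
\end{equation}

{\bf Step 4.} We show that $K$ is positive in CASE II. Let $r=\min p=p(v)$. We first claim that
\begin{equation}\label{inr}
r\ge(1-o(1))d_n .
\end{equation}
We may assume $r\le d_n$. Let $G_1=G\cap\{p\ge1-n^{-1/2}\}$ and $F=nN(G_1^c)$. On $G$ we have $N\le2\lambda\sigma$, and $\sigma(G\setminus G_1)\le Ce^{-\sqrt n}$ by \eqref{BS}. So $rF\le m+n^{-5}\le Cd_n^2$.

We use \eqref{slice} with $Q=P$. The mass $\tau=N^x(G_1)$ is at most $\tau^*=(\theta+x\rho/n)/(1-n^{-1/2})$, and $\theta\le\tau^*\le2$. By Jensen's inequality and \eqref{cap},
\begin{equation*}
\int_{G_1}u\cdot v\,dN^x\le\tau\sqrt{\frac2n\log\frac{8\lambda}\tau}\le\tau^*g(x),\qquad\text{where }g=\sqrt{\frac2n\log\frac{8\lambda}\theta}.
\end{equation*}
Thus $\rho\le n\tau^*g+F$. Define $x_1<r$ by $\theta(x_1)=(\log n)/n$. On $[0,x_1]$ we have $xg=o(1)$, so $\rho\le(1+o(1))(n\theta g+F)$. Since $g\ge n^{-1/2}$,
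\begin{equation*}
g'=\frac{\rho}{n\theta g}\le1+o(1)+\frac{2F\sqrt n}{\log n}.
\end{equation*}
Integration gives $g(x_1)-g(0)\le(1+o(1))r+C/\sqrt n$. Here $g(x_1)=(1-o(1))d_n$, and $g(0)\le C/\sqrt n$ by Gr\"unbaum's inequality. This proves \eqref{inr}.

Since $b+rB\subset K$, \eqref{force} and \eqref{fine} yield
\begin{equation*}
r|\Phi|-n^{-5}\le\Phi\cdot b\le\Big(|z|+\frac C{\sqrt n}\Big)|\Phi|-\Phi\cdot T^{-1}\Phi .
\end{equation*}
By \eqref{inr} this forces $|\Phi|\le n^{-4}$. Then \eqref{fine} gives $|b|\le|z|+C/\sqrt n<r$, so the origin is interior to $K$.

{\bf Step 5.} Let $K$ be positive. By \eqref{caseI} and \eqref{fine}, $|b-z|\le C/\sqrt n$. On $\{h>n^{-2}\}$ we have $N\le n^3\sigma$. By Lemma 3.4 and the Cauchy-Schwarz inequality, $N(h\le n^{-2})\le C(12/n^2)^{n/4}\le n^{-n/3}$. So Lemma 3.3(a) gives $p\ge1-Cn^{-1/6}$. Finally, $c\le\Vb(P)\le1$ shows that our initial dilation had ratio $1+O(1/n)$. This proves \eqref{main}. \eop

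\section{\bf Proof of Theorem 1.2}

If $K$ is a positive solution, then $0\in K$ and \eqref{main} give $|z|\le1+Cd_n$. So there is none when $|z|\ge1+\delta$.

For uniqueness, the bounds in Lemma 1 do not control second derivatives, so we cannot linearize \eqref{eq}. We use the second variation of volume instead.

\begin{stmt}{Lemma 4.1}
Let $K_0,K_1$ be convex bodies with $\Vb(K_i)\ge1$, $\E h_{K_i}\le1+C/n$ and $|h_{K_i}-1|\le\epsilon:=Cn^{-1/6}$. Put $K_t=(1-t)K_0+tK_1$, $\varphi=h_{K_1}-h_{K_0}$ and $\alpha(t)=\frac{d}{dt}\log V(K_t)$. Then for $0<t<1$,
\begin{equation*}
-\frac{\alpha'(t)}n\ge\frac{c\,n^{1/6}}{\log n}\ \min_{a\in\R^n}\int\Big(\varphi-\frac{\alpha(t)}nh_{K_t}-a\cdot u\Big)^2dN_{K_t}.
\end{equation*}
\end{stmt}

{\bf Proof.} Both sides are continuous in $K_0$ and $K_1$. So we may assume that these bodies are smooth with positive curvature. The body $Q=K_t$ satisfies the same three hypotheses.

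We first show that $\Cov(Q)\le(C/n)I$. Let $s^2$ be the variance of $x\cdot e$ on $Q$, where $|e|=1$. The law of $x\cdot e$ is log-concave. So its two quartiles are at least $cs$ apart, and its density there is at least $c/s$. The two corresponding sections of $Q$ have volume radius at least $(c/(s\sqrt n))^{1/(n-1)}$. Bound $h_Q(u)$ from below by the support function of the upper section if $u\cdot e>0$, and of the lower one otherwise. Urysohn's inequality in dimension $n-1$ gives
\begin{equation*}
1+\frac Cn\ge\E h_Q\ge\Big(1-\frac1n\Big)\Big(\frac c{s\sqrt n}\Big)^{1/(n-1)}+\frac{cs}{\sqrt n} .
\end{equation*}
Thus $s\sqrt n\le C(1+\log_+(s\sqrt n))$, and $s\le C/\sqrt n$. By Theorem B, $Q$ has Poincar\'e constant $\gamma\le C(\log n)/n$.

Let $\nu$ be the outer normal of $\partial Q$, and regard $\varphi=\varphi(\nu)$ as a function on $\partial Q$. Write $V=V(Q)$. Since $\int_{\partial Q}\varphi=\alpha V$, we can solve $\Delta\psi=\alpha$ in $Q$ with $\psi_\nu=\varphi$. Let $\mathrm{II}$ be the second fundamental form and $\nabla$ the gradient along $\partial Q$. Reilly's formula and the second variation formula (see \cite{KM}) give
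\begin{align*}
\alpha^2V-\int_Q|D^2\psi|^2&=\int_{\partial Q}\big(\varphi^2\tr\mathrm{II}+\mathrm{II}(\nabla\psi,\nabla\psi)-2\nabla\varphi\cdot\nabla\psi\big)\\
&\ge\int_{\partial Q}\big(\varphi^2\tr\mathrm{II}-\mathrm{II}^{-1}(\nabla\varphi,\nabla\varphi)\big)=\frac{d^2}{dt^2}V(K_t).
\end{align*}
Let $Y=D\psi-\alpha x/n-a$, with $a$ chosen so that $\int_QY=0$. Then $\operatorname{div}Y=0$ and
\begin{equation*}
M:=\int_Q|DY|^2\le\int_Q|D^2\psi|^2\le-\alpha'V,\qquad\int_Q|Y|^2\le\gamma M .
\end{equation*}
The divergence theorem for $|Y|^2x$ and $(x\cdot Y)Y$, with $|x|\le2$, gives
\begin{equation*}
\int_{\partial Q}|Y|^2\,x\cdot\nu\le(n\gamma+4\sqrt\gamma)M,\qquad\int_{\partial Q}(x\cdot Y)(Y\cdot\nu)\le(\gamma+2\sqrt\gamma)M .
\end{equation*}
On $\partial Q$ we have $x\cdot\nu\ge1-\epsilon$ and $|x|\le1+\epsilon$. So $|x-\nu|^2\le5\epsilon$, and $(Y\cdot\nu)^2\le2(x\cdot Y)(Y\cdot\nu)+5\epsilon|Y|^2$. Therefore
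\begin{equation*}
\int_{\partial Q}(Y\cdot\nu)^2\le Cn^{-1/6}(\log n)M .
\end{equation*}
Since $Y\cdot\nu=\varphi-\alpha h_Q(\nu)/n-a\cdot\nu$, the lemma follows. \eop

{\bf Uniqueness in Theorem 1.2.} Let $|z|\le1-\delta$, and let $K,L$ be positive solutions. By Lemma 1, Lemma 4.1 applies to $K_0=K-z$ and $K_1=L-z$, and $\delta/2\le h_K,h_L\le3$. Put
\begin{equation*}
\varphi=h_L-h_K,\qquad J=\E\frac{f\varphi^2}{h_Kh_L},\qquad\beta=\min_{a\in\R^n}\|\varphi-a\cdot u\|_2 .
\end{equation*}
We have $d(N_K-N_L)=f\varphi\,(h_Kh_L)^{-1}d\sigma$, and this measure annihilates linear functions. So $\varphi$ is orthogonal to the linear functions for the weight $f/(h_Kh_L)$, and $J\le C\beta^2$. Since also $J\le Cn^{-1/3}$, we have $J\le Cn^{-1/6}\beta$.

The function $\log V(K_t)$ is concave and takes the same value at $t=0$ and $t=1$. Hence
\begin{equation*}
|\alpha(t)|\le\alpha(0)-\alpha(1)=n\int\varphi\,d(N_K-N_L)=nJ ,
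\end{equation*}
and so $\|\alpha h_{K_t}/n\|_2\le\beta/2$. By the concavity of $(\det)^{1/(n-1)}$ we have $S_{K_t}\ge c\Hn$, and $\Vb(K_t)\le C$ by \eqref{mink}. Thus $N_{K_t}\ge c\sigma$. Integrating Lemma 4.1 in $t$ gives
\begin{equation*}
C\beta^2\ge J\ge\frac{c\,n^{1/6}}{\log n}\,\beta^2 .
\end{equation*}
For large $n$ this forces $\beta=J=0$, and $K=L$. \eop

Existence will be proved by iterating the classical Minkowski problem. We allow an atom in the data, for use in Section 5.

\begin{stmt}{Lemma 4.2}
There is $A=A(\lambda)\ge2$ with the following property. Let $P$ be centred with $N_P=g\sigma+a\delta_{-e}$, where $a\ge0$, $\E g=1$, $g\ge1/(12\lambda)$ and $\|g\|_2\le6\lambda$. Then $p=h_P$ satisfies
\begin{equation*}
\Vb(P)\ge1/2,\qquad\|p-1\|_2\le A/n,\qquad p\le1+Ad_n .
\end{equation*}
If $na\ge n^{-1/2}$, then also $p(-e)\le(1+o(1))d_n$.
\end{stmt}

{\bf Proof.} The half-ball $L=B\cap\{x\cdot e\ge0\}$ has $\int h_L\,dN_P\le1$. So $\Vb(P)\ge1/2$ by \eqref{mink}, and $\|(1-p)_+\|_2\le2/n$ by \eqref{BS}. Since $\E[gp]\le1$,
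\begin{equation*}
\E[g(p-1)_+]\le\E[g(1-p)_+]\le12\lambda/n .
\end{equation*}
Hence $\|p-1\|_1\le C/n$. Also $S_P\ge c\Hn$. Lemma 3.1 now gives the other two bounds.

Suppose $na\ge n^{-1/2}$. The facet with normal $-e$ has area $naV(P)$, which is at least $c/n$ times the area of $B\cap e^\perp$. So its volume radius $r_0$ is at least $1-(\log n+C)/n$. Let $s=d_n+n^{-1/2}$ and $\Omega=\{d_n\le-u\cdot e\le s\}$. Then $\sigma(\Omega)\ge c(1-s^2)^{(n-3)/2}\ge n^{-2}$. By Lemma 3.1 with $q=\log n$, the average of $p$ over $\Omega$ is at most $1+C\sqrt{\log n}/n$. By Urysohn's inequality for the facet, this average is at least $r_0\sqrt{1-s^2}+d_np(-e)$. Therefore
\begin{equation*}
d_np(-e)\le(1+o(1))\Big(\frac{\log n}n+\frac{s^2}2\Big)=(1+o(1))d_n^2 ,
\end{equation*}
which proves the lemma. \eop

Let $\mathcal{X}$ be the set of support functions $p$ of compact convex subsets of $2B$ with $\|p-1\|_2\le A/n$. It is convex and compact in $C(\Sn)$. Let $\zeta$ be either the constant $1/n$ or the function $|u'|/n$, where $u'=u-(u\cdot e)e$ for a fixed unit vector $e$. For $p\in\mathcal{X}$ and $|b|\le2$ put
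\begin{equation*}
g_{p,b}=\frac f{\max\{p+b\cdot u,\ \zeta\}},\qquad\Phi_p(b)=n\E[g_{p,b}\,u].
\end{equation*}
The set $G$ in \eqref{G} has $\sigma(G^c)\le4e^{-cn}$, and $\E\zeta^{-4}\le Cn^4$. It follows that $1/2\le\E g_{p,b}\le3$ and $\|g_{p,b}\|_2\le3\lambda$. Also $g_{p,b}\ge1/(4\lambda)$. So $g_{p,b}/\E g_{p,b}$ is admissible in Lemma 4.2. By Lemma 3.2,
\begin{equation}\label{Phi}
|\Phi_p(b)-T(z-b)|\le C/\sqrt n .
\end{equation}
The map $(p,b)\mapsto g_{p,b}$ is continuous into $L^1$. The value $g_{p,b}(u)$ is nonincreasing in $b\cdot u$, and strictly decreasing on most of the sphere. Hence
\begin{equation}\label{mono}
(\Phi_p(b)-\Phi_p(b'))\cdot(b-b')<0\qquad\text{for }b\ne b' .
\end{equation}

{\bf Existence in Theorem 1.2.} Let $|z|\le1-\delta$ and $\zeta=1/n$. By \eqref{Phi}, the field $\Phi_p$ points inwards on a sphere of radius $O(n^{-1/2})$ about $z$. So it has a zero $b(p)$ inside this sphere. By \eqref{mono} the zero is unique, and thus continuous in $p$. Let $\mathcal{T}p$ be the support function of the centred body $P$ with
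\begin{equation*}
N_P=\frac{g_{p,b(p)}\,\sigma}{\E g_{p,b(p)}} .
\end{equation*}
By Lemma 4.2, $\mathcal{T}$ maps $\mathcal{X}$ continuously into itself. Schauder's theorem gives a fixed point $p=h_P$.

Since $N_P\le Cn\sigma$, Lemma 3.3(a) gives $p\ge1-Cn^{-1/6}$. So $K=P+b(p)$ has $h_K\ge\delta/2>\zeta$. Consequently $h_K\,dN_K$ is a multiple of $f\,d\sigma$. Both are probability measures, so \eqref{neq} holds, and a dilate of $K$ is a positive solution. \eop

\section{\bf Proof of Theorem 1.1}

Part (i) follows from Lemma 1 and Theorem 1.2. We prove (ii).

{\bf Step 1.} We choose the direction of the facet. Let $d=(1+\delta/2)d_n$. The function $F\mapsto|(dI+FT^{-1})^{-1}z|$ exceeds $1$ at $F=0$ and tends to $0$ as $F\to\infty$. So there are $F_0>0$ and a unit vector $e_0$ with $z=de_0+F_0T^{-1}e_0$. This identity gives $\delta d_n/(2\lambda)\le F_0\le\lambda|z|\le C\sqrt n$. Fix any unit vector $e$ with $|e-e_0|<1/n$. Then
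\begin{equation}\label{ze}
z=de+F_0T^{-1}e+O(n^{-1/2}).
\end{equation}

{\bf Step 2.} We solve a truncated problem. Take $\zeta=|u'|/n$ and
\begin{equation*}
\mathcal{X}_e=\{p\in\mathcal{X}:\ 0\le p(-e)\le d\}.
\end{equation*}
This set is convex and compact. It contains the support function of $B\cap\{x\cdot e\ge0\}$. Given $p\in\mathcal{X}_e$, let $\Pi=\{b:\ b\cdot e=p(-e)\}$, and choose $F^*$ so that $b^*=z-F^*T^{-1}e$ lies in $\Pi$. By \eqref{ze},
\begin{equation*}
(F^*-F_0)\,e\cdot T^{-1}e=d-p(-e)+O(n^{-1/2}).
\end{equation*}
Hence $F^*\ge F_0-Cn^{-1/2}$ and $|b^*|\le Cd_n$. By \eqref{Phi},
\begin{equation*}
\Phi_p(b)=F^*e+T(b^*-b)+O(n^{-1/2}).
\end{equation*}
So the component of $\Phi_p$ parallel to $\Pi$ points inwards on a sphere in $\Pi$ of radius $O(n^{-1/2})$ about $b^*$. It vanishes at a point $b(p)$ inside this sphere, which is unique by \eqref{mono} and continuous in $p$. Thus $\Phi_p(b(p))=Fe$ with $F\ge F_0-Cn^{-1/2}\ge n^{-1/2}$.

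The measure
\begin{equation}\label{atom}
\frac{g_{p,b(p)}\,\sigma+(F/n)\,\delta_{-e}}{\E g_{p,b(p)}}
\end{equation}
has barycentre $0$, so it equals $N_P$ for a centred body $P$. By Lemma 4.2, the continuous map $p\mapsto h_P$ sends $\mathcal{X}_e$ into itself. Let $p=h_P$ be a fixed point, and put $K=P+b(p)$ and $h=h_K$. Then $h(-e)=0$, so $K\subset\{x\cdot e\ge0\}$. Also $\Vb(K)\le C$ by \eqref{mink}.

{\bf Step 3.} We remove the truncation by showing that $h\ge|u'|/4$. The density in \eqref{atom} is at most $n^3$ where $|u'|\ge1/n$. Its integral over $\{|u'|<1/n\}$ is at most $6\lambda\,\sigma(|u'|<1/n)^{1/2}\le n^{-n/3}$. So Lemma 3.3(b) applies. As $|b(p)|\le Cd_n$, for each unit vector $v\perp e$ there is $x\in K$ with
\begin{equation*}
x\cdot v\ge0.6,\qquad0\le x\cdot e\le2n^{-1/5}.
\end{equation*}
This gives $h(u)\ge0.6|u'|$ when $u\cdot e\ge0$.

For the other hemisphere, extend $h$ to be homogeneous of degree one and put $U(y)=h(y-e)$ for $y\in e^\perp$. This function is convex, $U(0)=0$, and $U(y)\ge0.6|y|-2n^{-1/5}$. In particular $U(y)\ge|y|/2$ when $|y|\ge1/16$. On $\Omega=\{0<|y|<1/16\}$, the Monge-Amp\`ere measure of $U$ is absolutely continuous. Its density is $(1+|y|^2)^{-(n+1)/2}$ times the density of $S_K$ in the direction of $y-e$, and so is at most $Cn/|y|$. The convex function $\underline U=|y|/4+|y|^2$ satisfies $\underline U\le U$ on $\partial\Omega$, and
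\begin{equation*}
\det D^2\underline U=2\Big(2+\frac1{4|y|}\Big)^{n-2}\ge\frac{4^{n-4}}{|y|}\ge\frac{Cn}{|y|}\qquad\text{in }\Omega .
\end{equation*}
The comparison principle for Aleksandrov solutions \cite{Fig} gives $U\ge\underline U$ in $\Omega$. Hence $h\ge|u'|/4\ge\zeta$ on the whole sphere.

It follows that $0\in K$. Since $h$ vanishes at the atom, \eqref{atom} shows that $h\,dN_K$ is a multiple of $f\,d\sigma$, and hence equal to it. So a dilate of $K$ solves \eqref{eq}. Its surface area measure has exactly one atom, at $-e$, and the corresponding facet contains the origin. Different vectors $e$ therefore give different solutions. \eop

{\bf Proof of Corollary 1.3.} Let $\|f-1\|_{L^\infty}\le\epsilon$, where $\epsilon=\epsilon(n)\to0$. Then $n\E[f\,u\otimes u]=I+O(\epsilon)$, so
\begin{equation*}
|z_f|\le(1+o(1))\,n\epsilon\,\E|u_1|=(1+o(1))\,\epsilon\sqrt{2n/\pi} .
\end{equation*}
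Equality holds asymptotically for $f=1+\epsilon\operatorname{sgn}u_1$. Since $\epsilon\sqrt{2n/\pi}=d_n$ exactly when $\epsilon=\sqrt{\pi\log n}/n$, the result follows from Theorem 1.1 with $\lambda=2$ and arbitrary $\delta$. \eop

\end{document}
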